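\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Nonlinear instability for the Einstein-Vlasov system]{Nonlinear instability of highly relativistic star clusters for the Einstein-Vlasov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
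For the spherically symmetric, asymptotically flat Einstein-Vlasov system, we prove that a steady state $F(E)\chi(L)$ with decreasing $F$ is nonlinearly unstable whenever it has a growing mode. In particular, King models and polytropes of large central redshift are nonlinearly unstable, which answers a question of Had\v{z}i\'c, Lin and Rein. A generic smooth perturbation of size $\delta$ launches a solution that stays regular until its mass function has moved by a fixed amount. This happens at time $(1+o(1))\Lambda^{-1}|\log\delta|$, where $\Lambda$ is the linear growth rate. We also construct a weak solution that leaves the steady state from $t=-\infty$. The proof needs no regularity of the growing modes. It rests on an exact energy-Casimir identity, a three-time growth inequality, and a bound on the particle momenta that is uniform in $\delta$. The last bound comes from separating the Coulomb part of the force and removing the rest by a local conservation law.
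\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and formulation}
A star cluster in which collisions are rare is described by a density on phase space that is transported by its own gravitational field. In Newtonian gravity, isotropic clusters whose density decreases with the particle energy are nonlinearly stable, however deep their potential well \cite{LMR}. Zel'dovich and Podurets \cite{ZP} proposed in the 1960s that general relativity is different, and that such a cluster loses its stability when its central redshift is large. The relevant model is the Einstein-Vlasov system (EV).

We assume spherical symmetry and set the speed of light, the gravitational constant and the particle mass equal to one. In Schwarzschild coordinates the metric is
\[
-e^{2\mu(t,r)}dt^2+e^{2\lambda(t,r)}dr^2+r^2 g_{\mathbb S^2}.
\]
For $x,v\in\R^3$ put
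\[
r=|x|,\qquad \jv=\sqrt{1+|v|^2},\qquad u=\frac{x\cdot v}{r\jv},\qquad L=|x\times v|^2 .
\]
The density $f(t,x,v)\ge0$ is invariant under simultaneous rotations of $x$ and $v$, and solves
\begin{equation}\label{vlasov}
\partial_tf+\cT_ff=0,\qquad
\cT_f:=e^{\mu-\lambda}\frac v{\jv}\cdot\nabla_x-\Gamma\,\frac xr\cdot\nabla_v,\qquad
\Gamma:=\jv\big(e^{\mu-\lambda}\mu_r+u\lambda_t\big).
\end{equation}
The metric satisfies $\mu(t,\infty)=0$ and
\begin{equation}\label{field}
e^{-2\lambda}=1-\frac{2m}r,\qquad
\mu_r=e^{2\lambda}\Big(\frac m{r^2}+4\pi rp\Big),\qquad
\lambda_t=-4\pi re^{\mu+\lambda}j,
\end{equation}
where
\begin{equation}\label{moments}
(\rho,j,p)=\int_{\R^3}\jv\,(1,u,u^2)f\,dv,\qquad m(t,r)=\int_{|x|\le r}\rho\,dx .
\end{equation}
We call $m$ the mass function. Its limit at infinity is the ADM mass, which is conserved. By \eqref{field},
\begin{equation}\label{force}
\Gamma=\jv e^{\mu+\lambda}\Big(\frac m{r^2}+4\pi r(p-uj)\Big),
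\end{equation}
and \eqref{vlasov} has the conservative form
\begin{equation}\label{cons}
\partial_t(e^\lambda f)+\dv_x\Big(e^\mu\frac v{\jv}f\Big)-\dv_v\Big(e^\lambda\Gamma\frac xrf\Big)=0 .
\end{equation}

A \emph{regular datum} is a spherically symmetric $0\le\mathring f\in C_c^1(\R^6)$ with $2m<r$ for $r>0$. It launches a \emph{regular solution}; see Lemma \ref{local}. A \emph{weak solution} is a bounded, nonnegative, spherically symmetric $f$, weak-$*$ continuous in $t$ and compactly supported in $(x,v)$, with the following property. The first two equations in \eqref{field} define bounded functions $\lambda,\mu$, and the third one and \eqref{cons}, with $\Gamma$ given by \eqref{force}, hold in distributions.

\subsection{Steady states and the linearized system}
We consider static solutions $(f_*,\lambda_*,\mu_*)$ of the form
\begin{equation}\label{steady}
f_*=F(E)\chi(L)\not\equiv0,\qquad E:=e^{\mu_*(r)}\jv .
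\end{equation}

\smallskip
\textit{Hypotheses on the steady state.}
\begin{itemize}
\item[(H1)] $F$ is continuous on $(0,\infty)$. For some $e_0\in(0,1)$ it vanishes on $[e_0,\infty)$ and is $C^1$ with $F'<0$ on $(0,e_0)$.
\item[(H2)] $\chi\ge0$ is bounded and continuous on $[0,\infty)$, and $C^1$ where it is positive.
\item[(H3)] $\lambda_*$ and $\mu_*$ are generated by $f_*$ through \eqref{field}, and $\mu_*\in C^2(\R^3)$.
\end{itemize}
The set $\Omega:=\{f_*>0\}$ is then open and bounded. The boundedness of $\chi$ is no restriction, since large values of $L$ do not occur in $\Omega$. The case $\chi\equiv1$ is called isotropic.

Let $\omega:=|F'(E)|\chi(L)$, and let $H$ be the Hilbert space of spherically symmetric functions on $\Omega$ with
\[
\|g\|_H^2:=\iint_\Omega e^{\lambda_*}\frac{g^2}{\omega}\,dx\,dv<\infty .
\]
We write $\rho_g,j_g,p_g,m_g$ for the quantities \eqref{moments} formed with $g$, and set
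\begin{equation}\label{Q}
Q[g]:=(2r\mu_*'+1)\frac{m_g}{r^2}+4\pi r\,(p_g-uj_g).
\end{equation}
With $\cT:=\cT_{f_*}$, the linearization of \eqref{vlasov}--\eqref{field} at $f_*$ reads
\begin{equation}\label{lin}
\partial_tg=\cL g:=-\cT g+\cK g,\qquad \cK g:=-\omega Eu\,e^{\mu_*+\lambda_*}Q[g];
\end{equation}
see Lemma \ref{pert}. The operator $\cL$ generates a strongly continuous group on $H$. Define
\[
\Lambda:=\lim_{t\to\infty}\frac{\log\|e^{t\cL}\|}t,\qquad
\Lambda(g_0):=\limsup_{t\to\infty}\frac{\log\|e^{t\cL}g_0\|_H}t .
\]
We say that $f_*$ is \emph{linearly unstable} if $\Lambda>0$. By Lemma \ref{dich}, this is equivalent to the existence of a growing mode, that is, of an eigenvalue of $\cL$ with positive real part.

\subsection{A brief review of stability and instability for EV}
The linear theory of relativistic clusters goes back to Ipser and Thorne \cite{IT}, and its Hamiltonian structure was described by Kandrup and Morrison \cite{KM}. Simulations \cite{ST,AR,GSR} show a change from stability to instability as the central redshift grows. Had\v{z}i\'c and Rein \cite{HR1,HR2} proved linear stability at small redshift. G\"unther, Rein and Straub \cite{GRS} gave a Birman-Schwinger criterion for the presence of growing modes.

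The closest earlier work is that of Had\v{z}i\'c, Lin and Rein \cite{HLR}. They proved the existence of growing modes at large redshift, together with an exponential trichotomy for the linearized flow. Their theorem covers a general class of isotropic models, and we record it for the standard ones. Let
\begin{equation}\label{models}
F(E)=\Phi\Big(1-\frac E{e_0}\Big),\qquad \Phi(\eta)=(e^\eta-1)_+\quad\text{or}\quad \Phi(\eta)=\eta_+^k,\ \ 1\le k<\tfrac32 .
\end{equation}
These are the King model and the polytropes. For each $\kappa>0$ there is an isotropic steady state $f_\kappa$ of this form with $\log e_0-\mu_*(0)=\kappa$, and it satisfies (H1)--(H3); see \cite{RaRe} and \cite[Proposition 3.1]{Rein}. The parameter $\kappa$ measures the central redshift.

\begin{proposition}[{\cite[Theorem 1]{HLR}}]\label{HLRthm}
For each $\Phi$ in \eqref{models} there is $\kappa_0$ such that, for $\kappa>\kappa_0$, the system \eqref{lin} at $f_\kappa$ has an exponentially growing mode in $H$.
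\end{proposition}

The first open question listed in \cite{HLR} is whether these states are \emph{nonlinearly} unstable. The regularity of the growing modes is singled out there as an obstacle. We know of no published answer, and we refer to \cite{Rein} for a survey.

The nonlinear results for EV that we know of concern other regimes. They include the stability of Minkowski space \cite{RR,FJS,LT}, black hole formation from specially arranged data \cite{AKR2}, and phase mixing near Schwarzschild \cite{Eo}. For relativistic liquid stars, linear instability at large redshift was recently obtained in \cite{HX}. In other models, the passage from linear to nonlinear instability has been carried out for plasmas \cite{GS,Lin}, ideal flows \cite{Gre} and Newtonian stars \cite{Jang}.

\subsection{Main results}
Given a spherically symmetric $g_0\in C_c^\infty(\Omega)$, we take the initial data
\begin{equation}\label{data}
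\mathring f_\delta=\hat f_\delta+\delta g_0,\qquad \hat f_\delta\in C^1(\R^6)\ \text{spherically symmetric},\qquad (f_*-\delta^2)_+\le\hat f_\delta\le f_* .
\end{equation}
If $f_*\in C^1$, one may choose $\hat f_\delta=f_*$. Otherwise, as for the King model, $\hat f_\delta$ smooths the edge of the support; a suitable smooth function of $f_*$ will do. For small $\delta>0$ these data are regular.

\begin{theorem}\label{main}
Let $f_*$ satisfy {\rm(H1)--(H3)}, and let $g_0\in C_c^\infty(\Omega)$ be spherically symmetric with $\Lambda(g_0)>0$. There is $\eps_0>0$, depending only on $f_*$ and $\Lambda(g_0)$, such that the following holds for all sufficiently small $\delta$. The solution $f$ of EV with data \eqref{data} is regular on an interval $[0,T_\delta]$, its support there lies in a compact set that depends only on $f_*$, and
\begin{equation}\label{exit}
\sup_{r>0}|m(T_\delta,r)-m_*(r)|\ge\eps_0 .
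\end{equation}
Moreover, if $0<\gamma_1<\Lambda(g_0)$ and $\gamma_2>\Lambda$, then for small $\delta$
\begin{equation}\label{times}
T_\delta\le\frac{|\log\delta|}{\gamma_1}+C,\qquad \|f(t)-f_*\|_{L^1}\le C\delta e^{\gamma_2t}\quad(0\le t\le T_\delta),
\end{equation}
with $C$ independent of $\delta$. In particular, $T_\delta/|\log\delta|\to1/\Lambda$ when $\Lambda(g_0)=\Lambda$.
\end{theorem}

\begin{remark}\label{generic}
If $\Lambda>0$, then $\Lambda(g_0)=\Lambda$ for all $g_0$ outside a proper closed subspace of $H$; see Lemma \ref{dich}. Since $C_c^\infty(\Omega)$ is dense, every linearly unstable steady state is nonlinearly unstable.
\end{remark}

\begin{remark}
When $f_*\in C^1$, the perturbation $\delta g_0$ is small in every $C^k$ norm. By contrast, \eqref{exit} is a lower bound in a norm weaker than $L^1$. It is also geometric. The area radius $r$ and the mass $m$ are scalars, and $m=m_*(r)$ at every point of the static spacetime. Hence no change of coordinates removes the deviation.
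\end{remark}

Together with Proposition \ref{HLRthm}, this answers the question raised in \cite{HLR}.

\begin{theorem}\label{redshift}
Let $\Phi$ be as in \eqref{models}. For every $\kappa>\kappa_0$, the steady state $f_\kappa$ is nonlinearly unstable: there is $g_0\in C_c^\infty(\Omega)$ for which the conclusions of Theorem \ref{main} hold, with $T_\delta/|\log\delta|\to1/\Lambda$.
\end{theorem}

The same conclusion holds for any other model that satisfies (H1)--(H3) and has a growing mode. In the limit $\delta\to0$ we obtain a solution that departs from equilibrium without any initial perturbation.

\begin{theorem}\label{ancient}
Let $f_*$ satisfy {\rm(H1)--(H3)} and be linearly unstable. There is a weak solution $f$ on $(-\infty,0]$, with the ADM mass of $f_*$, such that $m(0,\cdot)\ne m_*$ and
\[
\|f(t)-f_*\|_{L^1}\le C_\gamma e^{\gamma t}\qquad\text{for all }t\le0\text{ and }0<\gamma<\Lambda .
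\]
\end{theorem}

\begin{remark}
We make no claim about the evolution after $T_\delta$. In particular, we do not prove the collapse to a black hole that simulations show for some perturbations. Nor do we prove that the solution in Theorem \ref{ancient} is regular.
\end{remark}

\subsection{Main difficulties and strategy of the proof}
There are three obstacles. We write $g=f-f_*$.

\medskip\noindent
{\bf (1) Growth without regularity of the modes.}
The usual schemes \cite{GS,Gre,Lin} insert a growing mode into the nonlinear terms, and therefore need its derivatives. For EV these are hard to control. The force contains the pointwise moments $p$ and $j$, the profile $F$ may be singular at $e_0$, and particle orbits may separate exponentially.

We never differentiate a mode. Instead we use an exact conservation law $D-W=\text{const}$. Here $D$ is a convex distance from $f$ to $f_*$, and $W$ depends only on the mass function, so that it is weakly continuous. The quadratic part of $D-W$ is the functional studied in \cite{IT,KM,HR1}. Thus $N:=\sqrt D$ can grow only through a quantity that survives weak limits. This lets us transfer the linear dichotomy to an inequality between $N(t-\tau)$, $N(t)$ and $N(t+\tau)$, which is then iterated. Inequalities of this type are due to Simon \cite{Simon}. The use of a conserved functional to control all but finitely many directions is familiar from \cite{GSS,LZ}.

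\medskip\noindent
{\bf (2) A logarithmic loss along characteristics.}
The argument in (1) needs the momenta to stay bounded, and so does the continuation of the solution. Along a characteristic,
\[
\frac d{dt}\log E=-ue^{\mu+\lambda}Q[g].
\]
The term $4\pi r(p_g-uj_g)$ in $Q[g]$ is small in $L^2$, but pointwise it is only known to be bounded. Taking absolute values therefore loses a factor $T_\delta\approx|\log\delta|$.

We remove this loss by an idea of Wang, Xiong and Zhang \cite[Section 7]{WXZ}. In their study of the Newtonian limit of the Vlasov-Maxwell-Boltzmann system, a direct estimate of the retarded field loses powers and logarithms of the speed of light. They split off the instantaneous Coulomb part and bound it by interpolating between $L^2$ and supremum norms. The difference is then converted by the continuity equation and integrated by parts.

Here the Coulomb part is $m_g/r^2$, and the balance of radial momentum takes the place of the continuity equation. It shows that $4\pi re^{\mu+\lambda}(p-uj)$ is a derivative along characteristics, up to terms of Coulomb type. The outcome is
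\[
\Big|\frac d{dt}\big(\log E-u\beta\big)\Big|\le CN^{2/3},\qquad |\beta|\le CN,
\]
for an explicit corrector $\beta$. As $N$ grows exponentially, the time integral of the right side is small uniformly in $\delta$. For EV, pointwise matter terms were rewritten as derivatives along characteristics in \cite{RRS,And}, in the study of regularity. The function $\beta$ resembles the shift of the maximal areal coordinates used in \cite{AKR1}.

\medskip\noindent
{\bf (3) The limit $\delta\to0$.}
The weak form of \eqref{cons} contains products of moments, which converge only weakly. The same momentum balance gives these products a div-curl structure, and this yields Theorem \ref{ancient}.

\subsection{Organization of the paper}
Section \ref{s2} contains the basic identities and the linear dichotomy. The energy estimates are proved in Section \ref{s3}, and the bound on the momenta in Section \ref{s4}. In Section \ref{s5} we pass to the linearized system and derive the three-time inequality. The theorems are proved in Section \ref{s6}.

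\subsection{Notations}
Constants $C$ depend only on $f_*$, unless a further dependence is indicated. A star marks the quantities that belong to the steady state. All functions on phase space, including test functions, are spherically symmetric, and elements of $H$ are extended by zero outside $\Omega$. The norms of $\rho$ and of other moments refer to Lebesgue measure on $\R^3$. A dot denotes the derivative along a characteristic.

\section{Preliminaries}\label{s2}

\subsection{Regular solutions and balance laws}
We use the following result of Rein and Rendall.

\begin{lemma}[\cite{RR}]\label{local}
Each regular datum launches a unique regular solution of \eqref{vlasov}--\eqref{field} on a maximal interval $[0,T_{\max})$. Here $f$, $\lambda$, $\mu$ and $\mu_r$ are $C^1$, and $f(t)$ has compact support. If $|v|$ stays bounded on the support of $f$ during $[0,T_{\max})$, then $T_{\max}=\infty$.
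\end{lemma}

Both $f$ and $L$ are constant along characteristics. The characteristic flow carries the measure $e^{\lambda(s)}dx\,dv$ to $e^{\lambda(t)}dx\,dv$, which is the content of \eqref{cons}.

Put $G(E):=\int_E^\infty F$. An integration by parts in the radial momentum $w=\jv u$, at fixed $L$, gives
\begin{equation}\label{G}
\int_{\R^3}\chi G(E)\,dv=e^{\mu_*}p_* .
\end{equation}
Let $p_T:=\frac12\int\frac{L}{r^2\jv}f\,dv$ be the tangential pressure.

\begin{lemma}\label{balance}
For $r>0$, regular solutions and the steady state satisfy
\begin{equation}\label{mom}
\partial_t(e^{2\lambda}j)+\frac1{r^2}\partial_r\big(r^2e^{\mu+\lambda}p\big)
=e^{\mu+\lambda}\Big(\frac2rp_T-e^{2\lambda}\frac m{r^2}(\rho+p)\Big).
\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{vlasov} by $w$ and integrate in $v$. Since $v\cdot\nabla_xw=L/r^3$, we find
\begin{equation}\label{mom0}
j_t+2\lambda_tj+e^{\mu-\lambda}\Big(p_r+\frac2r(p-p_T)+\mu_r(\rho+p)\Big)=0 .
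\end{equation}
For the steady state, write \eqref{G} as
\[
r^2e^{\mu_*}p_*=\pi\int_0^\infty\!\!\int_\R\chi(L)\,G\Big(e^{\mu_*}\sqrt{1+w^2+L/r^2}\Big)\,dw\,dL .
\]
Differentiation in $r$ gives \eqref{mom0} with $j=0$. In both cases \eqref{field} yields
\[
(\mu+\lambda)_r=4\pi re^{2\lambda}(\rho+p),\qquad\text{hence}\qquad
\mu_r(\rho+p)-(\mu+\lambda)_r\,p=e^{2\lambda}\frac m{r^2}(\rho+p).
\]
Multiplying \eqref{mom0} by $e^{2\lambda}$ now gives \eqref{mom}.
\end{proof}

\begin{lemma}\label{pert}
Let $f$ be a regular solution and $g=f-f_*$. Then
\begin{gather}
\mu_r-\mu_*'=e^{2\lambda}\Big((2r\mu_*'+1)\frac{m_g}{r^2}+4\pi rp_g\Big),\label{dmu}\\
\cT_fE=-Eu\big(e^{\mu-\lambda}(\mu_r-\mu_*')+u\lambda_t\big)=-Eu\,e^{\mu+\lambda}Q[g],\label{dE}\\
\partial_tg+\cT_fg=-\omega Eu\,e^{\mu+\lambda}Q[g]\qquad\text{in }\Omega .\label{eqg}
\end{gather}
\end{lemma}

\begin{proof}
Subtract the equations for $e^{-2\lambda}\mu_r$ and $e^{-2\lambda_*}\mu_*'$, and use $e^{-2\lambda_*}-e^{-2\lambda}=2m_g/r$. This gives \eqref{dmu}. The first equality in \eqref{dE} follows from the definition of $\cT_f$. The second follows from \eqref{dmu}, \eqref{field} and $j=j_g$. Finally, $\cT_fL=0$, so $\cT_ff_*=-\omega\,\cT_fE$ in $\Omega$. This gives \eqref{eqg}.
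\end{proof}

\subsection{Exponential dichotomy for the linearized system}
We call $\gamma>0$ \emph{nonresonant} if no eigenvalue of $\cL$ has real part $\gamma$. The next lemma is a weak form of the trichotomy in \cite{HLR}. We include a proof because our class of steady states is larger.

\begin{lemma}\label{dich}
The operator $\cL$ generates a strongly continuous group on $H$, and the functions $\omega\phi$ with $\phi\in C_c^1(\Omega)$ form a core for $\cL^*$. For each $\gamma>0$, only finitely many eigenvalues have real part at least $\gamma$. If $\gamma$ is nonresonant, there are $a,C_\gamma>0$ and a projection $\Pi_\gamma$ of finite rank, commuting with the group, such that
\begin{equation}\label{dicho}
\|e^{t\cL}(I-\Pi_\gamma)\|\le C_\gamma e^{(\gamma-a)t},\qquad
\|e^{-t\cL}\Pi_\gamma\|\le C_\gamma e^{-(\gamma+a)t},\qquad t\ge0 .
\end{equation}
One has $\Pi_\gamma=0$ exactly when $\gamma>\Lambda$. If $\Lambda>0$, then $\Lambda(g_0)=\Lambda$ outside a proper closed subspace of $H$.
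\end{lemma}

\begin{proof}
By (H3), the vector field of $\cT$ is $C^1$. Its flow preserves $\Omega$, $\omega$ and the measure $e^{\lambda_*}dx\,dv$. Hence $\cT$ is skew-adjoint on $H$. The functions $\omega\phi$ form a dense subspace that is invariant under the flow, and thus a core.

Using $E$ as a radial variable in $v$, we see that $\sup_x\int\omega\,dv\le CF(e^{\mu_*(0)})<\infty$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{Hmom}
\|(\rho_g,j_g,p_g)\|_{L^2}\le C\|g\|_H,\qquad |m_g(r)|\le C\|g\|_H\min\{r^{3/2},1\}.
\end{equation}
Split $\cK=\cK_0+\cK_1$, where $\cK_1$ contains the term with $m_g$. Then $\cK_0$ is bounded, and
\[
\langle h,\cK_0g\rangle_H=-\int4\pi re^{2\mu_*+2\lambda_*}(j_hp_g-p_hj_g)\,dx ,
\]
so it is skew-adjoint. If $g_n\rightharpoonup0$ in $H$, then $m_{g_n}\to0$ pointwise. By \eqref{Hmom} and dominated convergence, $m_{g_n}/r^2\to0$ in $L^2$. Thus $\cK_1$ is compact.

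Therefore $\cL$ is a compact perturbation of a skew-adjoint operator, and its essential growth bound is at most zero \cite[Proposition IV.2.12]{EN}. The finiteness of the set of eigenvalues and \eqref{dicho} follow from \cite[Section V.3]{EN}. Here $\Pi_\gamma$ is the spectral projection for the eigenvalues with real part greater than $\gamma$. If $\Lambda>0$, it is the largest real part of an eigenvalue. For $\gamma<\Lambda$ close to $\Lambda$, we then have $\Lambda(g_0)=\Lambda$ whenever $\Pi_\gamma g_0\ne0$.
\end{proof}

\section{$L^2$-Estimates for the Perturbation}\label{s3}

Only the values of $F$ on $[e^{\mu_*(0)},\infty)$ enter the problem. We redefine $F$ to the left of this interval as an affine function, keeping it $C^1$. Then $F$ maps $(-\infty,e_0]$ bijectively onto $[0,\infty)$. Put
\[
\Psi(s):=-\int_0^sF^{-1},\qquad s\ge0 .
\]
This function is convex, $C^1$ on $[0,\infty)$ and $C^2$ on $(0,\infty)$. Young's inequality reads
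\begin{equation}\label{young0}
\Psi(s)+es+G(e)\ge0\qquad(s\ge0,\ e\in\R),
\end{equation}
with equality for $s=F(e)$.

Fix
\[
K:=F(e^{\mu_*(0)})+1,\qquad e_1:=\frac{1+e_0}2,\qquad \cZ:=\{E\le e_1\}.
\]
The set $\cZ$ is compact because $e_1<1$. For a regular datum $f$ with $f\le K\chi$, define
\begin{gather*}
\sd:=\chi\Psi(f/\chi)+Ef+\chi G(E)\ge0,\qquad D:=\iint e^\lambda\sd\,dx\,dv,\qquad N:=\sqrt D,\\
W:=\int_0^\infty e^{\mu_*-\lambda_*}(2r\mu_*'+1)\big(\cosh(\lambda-\lambda_*)-1\big)\,dr\ge0,
\end{gather*}
with $\sd=0$ where $\chi=0$. The bound $f\le K\chi$ is preserved by the evolution. With $g=f-f_*$, we also put
\[
\varrho(x):=\int\jv|g|\,dv,\qquad \fm(r):=\int_{|x|\le r}\varrho\,dx,\qquad U_\theta:=\{E>e_0-\theta\}\cup\{\chi<\theta\}.
\]
For $\theta>0$, the complement of $U_\theta$ is a compact subset of $\Omega$. Applying \eqref{young0} with $e=E-b$ gives
\begin{equation}\label{young}
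b\,g\le\sd+\chi\int_0^b\big(F(E-s)-F(E)\big)\,ds\qquad\text{for all }b\in\R .
\end{equation}

\begin{lemma}\label{static}
Let $f$ be a regular datum with $f\le K\chi$ and $\supp f\subset\cZ$. Then
\begin{gather}
\|\varrho\|_{L^\infty}\le C,\qquad \|\varrho\|_{L^2}\le CN,\qquad \fm(r)\le C\min\{r^3,\ Nr^{3/2},\ N\},\label{rho}\\
\iint_{U_\theta}|g|\,dx\,dv\le\frac{N^2}\eta+C\eta\big(F(e_0-\theta-\eta)+\theta\big)\qquad(0<\eta,\theta\le1).\label{layer}
\end{gather}
There is $\eps_1\in(0,1)$, depending only on $f_*$, such that $N\le\eps_1$ implies
\begin{equation}\label{metric}
|\lambda-\lambda_*|\le C\frac{|m_g|}r\le CN,\qquad |\mu-\mu_*|\le CN,\qquad W\le C\int_0^\infty\frac{m_g^2}{r^2}\,dr\le CN^2 .
\end{equation}
\end{lemma}

\begin{proof}
The bound on $\|\varrho\|_{L^\infty}$ is immediate. Taking $b=\eta\operatorname{sgn}g$ in \eqref{young} gives
\begin{equation}\label{pointw}
|g|\le\frac{\sd}\eta+\chi\big(F(E-\eta)-F(E+\eta)\big)=\frac{\sd}\eta+\chi\int|F'(e)|\mathbf 1_{|E-e|<\eta}\,de .
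\end{equation}
For fixed $x$ and $e$, the set of $v$ with $(x,v)\in\cZ$ and $|E-e|<\eta$ has measure at most $C\eta$. Only $e\in[e^{\mu_*(0)}-1,e_0]$ contributes, and $F'$ is integrable there. Hence
\[
\varrho(x)\le C\Big(\frac1\eta\int\sd\,dv+\eta\Big),\qquad0<\eta\le1 .
\]
If $\int\sd\,dv\le1$, optimize in $\eta$; otherwise use $\varrho\le C$. In both cases $\varrho^2\le C\int\sd\,dv$. Since $\lambda\ge0$, this proves $\|\varrho\|_{L^2}\le CN$, and the bounds on $\fm$ follow.

To obtain \eqref{layer}, integrate \eqref{pointw} over $U_\theta\cap\cZ$. Where $E>e_0-\theta$, only $e>e_0-\theta-\eta$ contributes. On the rest of $U_\theta$ we have $\chi<\theta$.

Finally, $|m_g|/r\le\fm/r\le CN$, and $1-2m_*/r$ is bounded below by a positive constant. This gives the bounds on $\lambda-\lambda_*$ and $W$ for small $N$. By \eqref{dmu}, which uses only the first two equations in \eqref{field},
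\[
|\mu-\mu_*|\le C\int_0^\infty\Big(\frac{\fm}{r^2}+r\varrho\Big)dr\le CN .
\]
Here we used \eqref{rho} and the fact that $\varrho$ is supported in a fixed ball.
\end{proof}

We say that a regular solution is \emph{controlled} on an interval $I$ if
\begin{equation}\label{controlled}
f(t)\le K\chi,\qquad \supp f(t)\subset\cZ,\qquad N(t)\le\eps_1\qquad\text{for all }t\in I .
\end{equation}
By \eqref{force} and Lemma \ref{static}, $\Gamma$ is then bounded on $\cZ$ by a constant $C$.

\begin{lemma}\label{energy}
Along a regular solution with $f\le K\chi$, the quantity $D-W$ is constant. If the solution is controlled on $I$, then
\begin{equation}\label{gronwall}
N(t)\le e^{C|t-s|}N(s)\qquad\text{for all }s,t\in I .
\end{equation}
\end{lemma}

\begin{proof}
The integral of $e^\lambda\chi\Psi(f/\chi)$ is conserved, because $f$ and $\chi$ are constant along characteristics. For the other two terms in $D$ we use \eqref{cons}, \eqref{dE} and \eqref{G}:
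\[
\frac{dD}{dt}=\iint e^\lambda f\,\cT_fE\,dx\,dv+\int\lambda_te^{\lambda+\mu_*}p_*\,dx
=-\int e^{\lambda+\mu_*}\Big(e^{\mu-\lambda}(\mu_r-\mu_*')j+\lambda_tp_g\Big)dx .
\]
By \eqref{dmu} and \eqref{field},
\[
e^{\mu-\lambda}(\mu_r-\mu_*')j=-\lambda_t\Big((2r\mu_*'+1)\frac{m_g}{4\pi r^3}+p_g\Big).
\]
The terms with $p_g$ cancel. Since $e^\lambda m_g/r=e^{-\lambda_*}\sinh(\lambda-\lambda_*)$, we obtain
\[
\frac{dD}{dt}=\int_0^\infty e^{\mu_*-\lambda_*}(2r\mu_*'+1)\sinh(\lambda-\lambda_*)\,\lambda_t\,dr=\frac{dW}{dt}.
\]
For a controlled solution, $|\lambda_t|\le Cr\varrho$. By Lemma \ref{static}, both $\lambda_t$ and $\lambda-\lambda_*$ have norm at most $CN$ in $L^2(dr)$. Thus $|dD/dt|\le CD$, which is \eqref{gronwall}.
\end{proof}

\section{Characteristics and the Bound on the Momenta}\label{s4}

The next estimate contains no factor that grows with the length of the time interval.

\begin{proposition}\label{support}
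Let $f$ be controlled on $[0,T]$. Along every characteristic in the support of $f$,
\begin{equation}\label{Ebound}
|\log E(t)-\log E(0)|\le C\Big(\sup_{[0,t]}N+\int_0^tN(s)^{2/3}\,ds\Big),\qquad0\le t\le T .
\end{equation}
\end{proposition}

\begin{proof}
By continuity we may assume $L>0$, so that the characteristic avoids $r=0$.

\smallskip\noindent{\it Step 1. The corrector.}
Define
\begin{align*}
\beta(t,r)&:=\frac{4\pi}{r^2}\int_0^rs^3e^{2\lambda}j\,ds,\\
S(t,r)&:=4\pi\int_0^rs^2e^{\mu+\lambda}\Big(p+2p_T-e^{2\lambda}\frac ms(\rho+p)\Big)ds .
\end{align*}
Multiply \eqref{mom} by $4\pi r^3$ and integrate by parts from $0$ to $r$. This gives the first of the identities
\begin{equation}\label{beta}
\beta_t=-4\pi re^{\mu+\lambda}p+\frac S{r^2},\qquad
\beta_r=4\pi re^{2\lambda}j-\frac{2\beta}r,\qquad
S_*=4\pi r^3e^{\mu_*+\lambda_*}p_* .
\end{equation}
The second follows from the definition of $\beta$, and the third is the first one for the steady state. Since $\dot r=e^{\mu-\lambda}u$,
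\[
\dot\beta=-4\pi re^{\mu+\lambda}(p-uj)+\frac S{r^2}-2e^{\mu-\lambda}u\frac\beta r .
\]
We use this to eliminate $p-uj$ from \eqref{dE}. The result is
\begin{equation}\label{corrected}
\frac d{dt}\big(\log E-u\beta\big)=-\beta\dot u
+u\Big(4\pi re^{\mu+\lambda}p_*-\frac S{r^2}+2e^{\mu-\lambda}u\frac\beta r-e^{\mu+\lambda}(2r\mu_*'+1)\frac{m_g}{r^2}\Big).
\end{equation}

\smallskip\noindent{\it Step 2. The Coulomb terms.}
Since $|j|\le\varrho$, we have $|\beta|\le C\fm/r\le CN$. On $\cZ$,
\[
|\dot u|=\Big|e^{\mu-\lambda}\frac{L}{r^3\jv^2}-(1-u^2)\frac\Gamma{\jv}\Big|\le\frac Cr .
\]
The moments $\rho,p,p_T$ differ from their steady values by at most $\varrho$. By \eqref{metric}, the factors $e^{\mu+\lambda}$ and $e^{2\lambda}m/s=(e^{2\lambda}-1)/2$ differ from theirs by at most $CN$. Hence $|S-S_*|\le C(\fm+Nr^3)$. With the last identity in \eqref{beta}, this gives
\[
\Big|4\pi re^{\mu+\lambda}p_*-\frac S{r^2}\Big|\le C\Big(\frac{\fm}{r^2}+N\Big)\qquad\text{on }\cZ .
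\]
The right side of \eqref{corrected} is therefore bounded by $C(\fm/r^2+N)$. By \eqref{rho},
\[
\frac{\fm}{r^2}\le C\min\{r,\ Nr^{-1/2}\}\le CN^{2/3}.
\]
Integrating \eqref{corrected} in time proves \eqref{Ebound}.
\end{proof}

\section{The Linear Limit and the Three-Time Inequality}\label{s5}

\subsection{The linear limit}

\begin{proposition}\label{limit}
Let $f_n$ be solutions that are controlled on a compact interval $I$. Suppose that $\sigma_n\to0^+$ and that $\sup_IN_n/\sigma_n$ is bounded. Along a subsequence, $g_n:=(f_n-f_*)/\sigma_n$ converges for every $t\in I$, weakly as measures, to some $g(t)\in H$. Moreover,
\begin{gather}
g(t)=e^{(t-s)\cL}g(s)\qquad(s,t\in I),\label{lim1}\\
\|g(t)\|_H^2\le2\liminf_{n\to\infty}\frac{D_n(t)}{\sigma_n^2},\qquad
\limsup_{n\to\infty}\frac{W_n(t)}{\sigma_n^2}\le C\|g(t)\|_H^2,\label{lim2}
\end{gather}
where $C$ depends only on $f_*$.
\end{proposition}

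\begin{proof}
{\it Step 1. The weak formulation.}
Let $\phi\in C_c^1(\Omega)$ and let $f=f_*+h$ be a controlled solution. By \eqref{eqg} and the invariance of $e^\lambda dx\,dv$,
\[
\frac d{dt}\iint e^\lambda\phi h=\iint e^\lambda h\,\cT_f\phi-\iint e^{\mu+2\lambda}\omega Eu\,\phi\,Q[h].
\]
By \eqref{force} and \eqref{metric},
\[
|\cT_f\phi-\cT\phi|\le C_\phi\Big(N+\frac{\fm}{r^2}+\varrho\Big),\qquad |Q[h]|\le C\Big(\frac{\fm}{r^2}+\varrho\Big).
\]
By \eqref{rho}, both $\varrho$ and $\fm/r^2$ have $L^2$ norm at most $CN$. We apply this to $f_n$ and divide by $\sigma_n$. Uniformly on $I$,
\begin{equation}\label{weak}
\frac d{dt}\iint e^{\lambda_n}\phi g_n=\iint e^{\lambda_*}\big(g_n\cT\phi+\phi\,\cK g_n\big)+O(\sigma_n)=O(1).
\end{equation}
The $g_n(t)$ are bounded in $L^1$, and $\lambda_n\to\lambda_*$ uniformly. By the Arzel\`a-Ascoli theorem and a diagonal argument, a subsequence converges for every $t$, against $C_c(\Omega)$, to a measure $g(t)$ on $\Omega$. This measure depends weakly continuously on $t$.

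\smallskip\noindent{\it Step 2. The limit belongs to $H$.}
Take $b=\sigma_n\phi$ in \eqref{young}, with $\phi\in C_c(\Omega)$. Multiply by $e^{\lambda_n}\sigma_n^{-2}$ and integrate. Since $F$ is $C^1$ near the energies that occur in $\supp\phi$, we obtain
\[
\int e^{\lambda_*}\phi\,dg(t)-\frac12\iint e^{\lambda_*}\omega\phi^2\le\liminf_{n\to\infty}\frac{D_n(t)}{\sigma_n^2}.
\]
By the Riesz representation theorem, $g(t)\in H$, and the first inequality in \eqref{lim2} holds. In particular, $g$ is bounded and weakly continuous with values in $H$.

\smallskip\noindent{\it Step 3. Convergence of the moments.}
Put $\vartheta:=F(e_0-\theta)+\theta$ and choose $\eta=\sigma_n\vartheta^{-1/2}$ in \eqref{layer}. Then
\[
\limsup_{n\to\infty}\iint_{U_\theta}|g_n(t)|\le C'\vartheta^{1/2},
\]
where $C'$ is independent of $\theta$. The right side tends to zero with $\theta$. Thus no mass of $g_n(t)$ is left on the boundary of $\Omega$ or outside it, and $g_n(t)\to g(t)$ against all continuous functions on $\R^6$.

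By \eqref{rho}, the moments $\rho_{g_n},j_{g_n},p_{g_n}$ are bounded in $L^2$, so they converge weakly there to $\rho_g,j_g,p_g$. Consequently $m_{g_n}\to m_g$ pointwise, and $|m_{g_n}|\le C'\min\{r^{3/2},1\}$. Now \eqref{metric}, dominated convergence and \eqref{Hmom} give
\[
\limsup_{n\to\infty}\frac{W_n(t)}{\sigma_n^2}\le C\int_0^\infty\frac{m_{g(t)}^2}{r^2}\,dr\le C\|g(t)\|_H^2 .
\]

\smallskip\noindent{\it Step 4. Identification of the limit.}
By Step 3 we may pass to the limit in the time integral of \eqref{weak}. This gives
\[
\frac d{dt}\langle g,\psi\rangle_H=\langle g,\cL^*\psi\rangle_H\qquad\text{for }\psi=\omega\phi .
\]
These functions form a core by Lemma \ref{dich}, so the identity holds for all $\psi$ in the domain of $\cL^*$. For such $\psi$, the function $s\mapsto\langle g(s),e^{(t-s)\cL^*}\psi\rangle_H$ has derivative zero. This proves \eqref{lim1}.
\end{proof}

\subsection{The three-time inequality}

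\begin{proposition}\label{three}
Let $\gamma>0$ be nonresonant. There are $\tau>0$ and $\eps_\gamma\in(0,\eps_1]$, depending only on $f_*$ and $\gamma$, with the following properties.
\begin{itemize}
\item[(a)] If $f$ is controlled and $N\le\eps_\gamma$ on $[t-\tau,t+\tau]$, then
\[
N(t)\le\tfrac12\max\big\{e^{\gamma\tau}N(t-\tau),\ e^{-\gamma\tau}N(t+\tau)\big\}.
\]
\item[(b)] If $\gamma>\Lambda$, and $f$ is controlled and $N\le\eps_\gamma$ on $[t-\tau,t]$, then $N(t)\le\frac12e^{\gamma\tau}N(t-\tau)$.
\end{itemize}
\end{proposition}

\begin{proof}
We may take $t=0$. Fix $\tau$ and suppose that (a) fails for every $\eps_\gamma$. Then there are controlled solutions $f_n$ with $\sigma_n:=N_n(0)\to0$, $\sigma_n>0$, and
\[
N_n(-\tau)\le2e^{-\gamma\tau}\sigma_n,\qquad N_n(\tau)\le2e^{\gamma\tau}\sigma_n .
\]
By \eqref{gronwall}, Proposition \ref{limit} applies on $[-\tau,\tau]$. The limit satisfies $\|g(\pm\tau)\|_H\le3e^{\pm\gamma\tau}$. By \eqref{lim1} and \eqref{dicho},
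\[
\|g(0)\|_H\le\|e^{\tau\cL}(I-\Pi_\gamma)g(-\tau)\|_H+\|e^{-\tau\cL}\Pi_\gamma g(\tau)\|_H\le6C_\gamma e^{-a\tau}.
\]
On the other hand, Lemma \ref{energy} and $W\ge0$ give
\[
\sigma_n^2=D_n(0)\le D_n(-\tau)+W_n(0).
\]
Divide by $\sigma_n^2$ and use \eqref{lim2}. We obtain
\[
1\le4e^{-2\gamma\tau}+36\,CC_\gamma^2e^{-2a\tau}.
\]
The constants do not depend on $\tau$, so this is false once $\tau$ is large. This proves (a).

For (b) we have $\Pi_\gamma=0$. The same argument then works on $[-\tau,0]$, with no use of the time $\tau$.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{redshift} and \ref{ancient}}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
For small $\delta$, the data \eqref{data} satisfy $0\le\mathring f_\delta\le K\chi$ and are supported in $\{E\le e_0\}$. On $\supp g_0$, the function $\Psi$ is $C^2$ near $F(E)$, so $\sd\le C_{g_0}\delta^2$ there. Elsewhere $\sd\le C|\mathring f_\delta-f_*|\le C\delta^2$, because $\Psi$ is Lipschitz on $[0,K]$. Hence
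\begin{equation}\label{N0}
N(0)\le C_0\delta,
\end{equation}
with $C_0$ depending on $f_*$ and $g_0$.

Fix a nonresonant $\gamma_0\in(0,\Lambda(g_0))$, and let $\eps\in(0,\eps_{\gamma_0}]$ be a number to be chosen in Step 3. Define
\[
T_\delta:=\sup\big\{T<T_{\max}:\ \supp f(t)\subset\cZ\ \text{ and }\ N(t)\le\eps\ \text{ for }0\le t\le T\big\}.
\]
The solution is controlled on $[0,T_\delta)$. By Proposition \ref{support}, there is $c_*>0$, depending only on $f_*$, with the following property:
\begin{equation}\label{crit}
\sup_{[0,T_\delta)}N+\int_0^{T_\delta}N^{2/3}\,dt\le c_*\quad\Longrightarrow\quad E\le\sqrt{e_0e_1}<e_1\ \text{ on }\supp f(t),\ t<T_\delta .
\end{equation}
If this condition holds and $T_\delta<\infty$, then $T_\delta<T_{\max}$ by Lemma \ref{local}. In that case continuity forces $N(T_\delta)=\eps$.

\smallskip\noindent{\it Step 1. Bounded time intervals.}
Fix $t_0>0$. By \eqref{N0} and \eqref{gronwall}, $N\le C_0e^{Ct_0}\delta$ on $[0,t_0]\cap[0,T_\delta)$. If $T_\delta\le t_0$ and $\delta$ is small, then the condition in \eqref{crit} holds, and so $N(T_\delta)=\eps$. This contradicts the bound just given. Hence $T_\delta\to\infty$ as $\delta\to0$.

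Apply Proposition \ref{limit} on $[0,t_0]$ to any sequence $\sigma_n=\delta_n\to0$. The limit has initial value $g_0$, so
\begin{equation}\label{start}
\liminf_{\delta\to0}\frac{N(t_0)}\delta\ge\frac1{\sqrt2}\|e^{t_0\cL}g_0\|_H .
\end{equation}

\smallskip\noindent{\it Step 2. Persistence of growth.}
Let $\gamma\in(0,\Lambda(g_0))$ be nonresonant, with $\tau$ and $\eps_\gamma$ from Proposition \ref{three}. Since $\gamma<\Lambda(g_0)$, there is a positive multiple $t_\gamma$ of $\tau$ with
\[
\|e^{t_\gamma\cL}g_0\|_H>2C_0e^{\gamma t_\gamma}.
\]
By \eqref{start} and \eqref{N0}, for small $\delta$ we have
\begin{equation}\label{seed}
N(t_\gamma)>C_0e^{\gamma t_\gamma}\delta\ge e^{\gamma t_\gamma}N(0).
\end{equation}
Thus the inequality
\begin{equation}\label{step}
N(k\tau)>e^{\gamma\tau}N\big((k-1)\tau\big)
\end{equation}
holds for some integer $k$ with $1\le k\le t_\gamma/\tau$.

If \eqref{step} holds for $k$, the first entry of the maximum in Proposition \ref{three}(a) is smaller than $N(k\tau)$. The second entry is then at least $2N(k\tau)$, so \eqref{step} holds for $k+1$. This is valid as long as $(k+1)\tau<T_\delta$ and $N\le\eps_\gamma$ on $[0,(k+1)\tau]$. Using \eqref{gronwall} between consecutive multiples of $\tau$, we conclude that
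\begin{equation}\label{growth}
N(s)\le A_\gamma e^{-\gamma(t-s)}N(t)\qquad\text{if }\ t_\gamma\le s\le t<T_\delta\ \text{ and }\ \sup_{[0,t]}N\le\eps_\gamma .
\end{equation}
The constant $A_\gamma$ depends only on $f_*$ and $\gamma$.

\smallskip\noindent{\it Step 3. Escape.}
For $\gamma=\gamma_0$, the last condition in \eqref{growth} holds for all $t<T_\delta$. Since $N(t_{\gamma_0})>0$ and $N\le\eps$, it follows that $T_\delta<\infty$. Moreover, by Step 1 and \eqref{growth},
\[
\int_0^{T_\delta}N^{2/3}\,dt\le o(1)+\frac3{2\gamma_0}(A_{\gamma_0}\eps)^{2/3}\qquad\text{as }\delta\to0 .
\]
We now fix $\eps$, depending only on $f_*$ and $\gamma_0$, so small that
\[
\eps+\frac3{2\gamma_0}(A_{\gamma_0}\eps)^{2/3}\le\frac{c_*}2 .
\]
Then \eqref{crit} applies for small $\delta$. The solution is regular on $[0,T_\delta]$, it is supported in $\cZ$ there, and $N(T_\delta)=\eps$.

By Lemma \ref{energy}, $W(T_\delta)\ge D(T_\delta)-D(0)\ge\eps^2/2$ for small $\delta$. Let $X:=\sup_r|m(T_\delta,r)-m_*(r)|$. From \eqref{metric} and \eqref{rho},
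\[
\frac{\eps^2}2\le C\int_0^\infty\min\Big\{\eps^2r,\frac{X^2}{r^2}\Big\}dr\le C\eps^{2/3}X^{4/3}.
\]
Hence $X\ge\eps/C=:\eps_0$, which is \eqref{exit}.

\smallskip\noindent{\it Step 4. The escape time.}
Let $\gamma\in(0,\Lambda(g_0))$ be nonresonant. By Step 1 and \eqref{growth} for $\gamma_0$, there is $\ell>0$, independent of $\delta$, such that $N\le\eps_\gamma$ on $[0,T_\delta-\ell]$. Apply \eqref{growth} for $\gamma$ with $t=T_\delta-\ell$, and use $N\le\eps$ on the remaining interval. This gives
\begin{equation}\label{back}
N(s)\le C'e^{-\gamma(T_\delta-s)},\qquad t_\gamma\le s\le T_\delta,
\end{equation}
with $C'$ independent of $\delta$. Taking $s=t_\gamma$ and using \eqref{seed}, we get $T_\delta\le\gamma^{-1}|\log\delta|+C''$. Nonresonant values are dense, so the first bound in \eqref{times} follows.

Next let $\gamma_2>\Lambda$. Proposition \ref{three}(b), \eqref{gronwall} and \eqref{N0} give $N(t)\le C'\delta e^{\gamma_2t}$ until $N$ first reaches $\eps_{\gamma_2}$. After that time $\delta e^{\gamma_2t}\ge\eps_{\gamma_2}/C'$, while $N\le\eps$. So the bound holds on all of $[0,T_\delta]$, with a larger constant. Since $\|f-f_*\|_{L^1}\le CN$, this is the second bound in \eqref{times}. At $t=T_\delta$ it also gives $T_\delta\ge\gamma_2^{-1}|\log\delta|-C''$. The last assertion follows on letting $\gamma_1$ and $\gamma_2$ tend to $\Lambda$.
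\end{proof}

\begin{proof}[Proof of Theorem \ref{redshift}]
For $\kappa>\kappa_0$, Proposition \ref{HLRthm} gives $\Lambda>0$. By Remark \ref{generic}, there is $g_0\in C_c^\infty(\Omega)$ with $\Lambda(g_0)=\Lambda$. Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ancient}]
Choose $g_0\in C_c^\infty(\Omega)$ with $\Lambda(g_0)=\Lambda$, and a sequence $\delta_n\to0$. Let $f_n$ be the corresponding solutions of Theorem \ref{main}, translated in time so that $T_{\delta_n}$ becomes $0$. They are controlled on $[-T_{\delta_n},0]$, and these intervals exhaust $(-\infty,0]$.

\smallskip\noindent{\it Step 1. Compactness.}
The $f_n$ are uniformly bounded and supported in $\cZ$, and the $\Gamma_n$ are uniformly bounded there. By \eqref{field}, the $\lambda_n$ are uniformly Lipschitz in $(t,r)$. By \eqref{cons}, the functions $e^{\lambda_n}f_n$ are weakly equicontinuous in time. Along a subsequence, $f_n(t)\to f(t)$ weak-$*$ in $L^\infty$ for every $t\le0$, and $f$ is weak-$*$ continuous.

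For each $t$, the moments converge weak-$*$, and $m_n,\lambda_n,\mu_n$ converge boundedly and uniformly in $r$. The limits satisfy \eqref{field}. The ADM mass of $f$ is that of $f_*$, and \eqref{exit} gives $m(0,\cdot)\ne m_*$. The exponential bound follows from \eqref{back}, \eqref{rho} and the weak lower semicontinuity of the $L^1$ norm.

\smallskip\noindent{\it Step 2. The Vlasov equation.}
All terms under the derivatives in \eqref{cons} are bounded. It therefore suffices to test against $\phi\in C_c^\infty$ supported in $\{t<0,\ x\ne0\}$. Only the force term needs an argument. Put $\zeta:=\jv\frac xr\cdot\nabla_v\phi$ and
\[
a_n:=\int\zeta f_n\,dv,\qquad b_n:=\int u\zeta f_n\,dv .
\]
By \eqref{force}, the force term is
\[
\iint e^{\mu_n+2\lambda_n}\Big(\frac{m_n}{r^2}a_n+4\pi r\,(p_na_n-j_nb_n)\Big)dx\,dt .
\]
Its first part converges by Step 1. For the second part, consider the bounded vector fields
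\[
Y_n:=r^2\big(e^{\lambda_n}a_n,\ e^{\mu_n}b_n\big),\qquad V_n:=\big(e^{\mu_n+\lambda_n}p_n,\ -e^{2\lambda_n}j_n\big)
\]
in the $(t,r)$ half plane. By \eqref{cons},
\[
\dv_{t,r}Y_n=r^2e^{\lambda_n}\int f_n\,(\partial_t+\cT_{f_n})\zeta\,dv ,
\]
which is uniformly bounded. By \eqref{mom}, $\operatorname{curl}_{t,r}V_n$ is uniformly bounded away from $r=0$. The div-curl lemma \cite{Murat} shows that
\[
Y_n\cdot V_n=r^2e^{\mu_n+2\lambda_n}(p_na_n-j_nb_n)
\]
converges in distributions to the product of the weak limits. That product is the same expression formed with $f$. Hence $f$ satisfies \eqref{cons}, and the proof is complete.
\end{proof}

\end{document}
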